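\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\parskip \medskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\q}{\mathbf{q}_n}
\newcommand{\un}{\mathbf{u}_n}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{Diam}

\begin{document}

\title{Typical distances and diameter of quadrangulations of growing genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study uniform bipartite quadrangulations with $n$ faces and genus $g$, where $g\to\infty$ and $g/n\to\theta\in[0,1/2)$. We prove that the distance between two uniform vertices, the largest distance from a uniform vertex and the diameter are asymptotic to $D$, $2D$ and $3D$ respectively. Here $D=(n/90g)^{1/4}\log g$ when $\theta=0$, and $D$ is a constant multiple of $\log n$ when $\theta>0$. This establishes, for quadrangulations, the behaviour conjectured by Budzinski, Chapuy and Louf in linear genus, and it covers the whole range between bounded and linear genus. It also gives the diameter of Brownian surfaces of large genus.
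\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we compute, to first order, the distances in a uniform random quadrangulation whose genus tends to infinity with its size. We rely on the Cori--Vauquelin--Schaeffer (CVS) construction, in which a quadrangulation is built from a labelled tree and distances to one vertex are read from the labels. In positive genus the labels are those of a plane tree whose law is very far from uniform, and most of our work consists of controlling their extremes.

On the sphere, distances are of order $n^{1/4}$ \cite{CS04} and the rescaled maps converge to the Brownian sphere \cite{LG13,Mie13}. In fixed genus the order is the same \cite{Cha10} and the limit is a Brownian surface \cite{BM22}. When the genus is proportional to the size, the local limits are hyperbolic, as shown by Budzinski and Louf \cite{BL21,BL22}; see \cite{Lio26} for maps with boundaries. For triangulations in that regime, Budzinski, Chapuy and Louf \cite{BCL23} proved that typical distances and the diameter are of order $\log n$. They conjectured that both converge after division by $\log n$, with limits in the ratio $1:3$. Between the two regimes, when $1\ll g\ll n$, we know of no earlier result giving the order of distances.

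We share our starting point with the work of Archer, Carrance and M\'enard \cite{ACM24}, who apply the CVS construction to trees with heavy-tailed offspring. They obtain the volume exponent of the resulting maps without identifying the metric. Distances are bounded above by label fluctuations along the contour, and below by the labels at which a path can leave a subtree. The labels are in turn analysed by decomposing the tree along a spine. Similar tools enter our proof, where the bias on the tree comes from the genus. The rare features which govern the answer are now long thin branches rather than hubs.

We turn to the model. Let $Q(n,g)$ be the number of rooted bipartite quadrangulations with $n$ faces of the orientable surface of genus $g$. Let $\q$ be uniform among them, with graph distance $d$. We assume throughout that $g=g_n$ satisfies
\begin{equation}\label{eq:regime}
g\to\infty,\qquad g/n\to\theta\in[0,1/2).
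\end{equation}
For $\theta>0$, it is proved in \cite{BL22} that there is $t_\theta\in(0,1/12]$ such that, along every such sequence,
\begin{equation}\label{eq:BL}
Q(n-1,g)/Q(n,g)\to t_\theta .
\end{equation}
Set $\lambda=\sqrt{1-12t_\theta}$ if $\theta>0$, and $\lambda=\sqrt{5g/2n}$ if $\theta=0$. Define $\beta,\kappa,D>0$ by
\begin{equation}\label{eq:kappa}
e^{\beta}=\frac{1+\lambda}{1-\lambda}=\frac{1+2\cosh\kappa}{3},\qquad D=\frac{\log g}{\kappa}.
\end{equation}
When $\theta=0$ this gives $\kappa\sim(90g/n)^{1/4}$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:regime}, and let $x,y$ be independent uniform vertices of $\q$. Then, in probability,
\[
\frac{d(x,y)}{D}\to1,\qquad \frac{\max_z d(x,z)}{D}\to2,\qquad \frac{\diam(\q)}{D}\to3 .
\]
\end{theorem}

The genus may grow arbitrarily slowly, so the theorem has a continuum consequence. Let $\mathbf S_g$ be the Brownian surface of genus $g$, that is, the Gromov--Hausdorff--Prokhorov limit in law of $(\q,(9/8n)^{1/4}d)$ for fixed $g$ \cite{BM22}.

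\begin{corollary}\label{cor:surfaces}
As $g\to\infty$, we have $(80g)^{1/4}\diam(\mathbf S_g)/\log g\to3$ in probability. For the distance between two points sampled from the volume measure, the corresponding limit is $1$.
\end{corollary}

All three upper bounds in Theorem \ref{thm:main} follow from one tail estimate.

\begin{theorem}\label{thm:tail}
Under \eqref{eq:regime}, for each fixed $r\in[1,4]$ we have $\Pb(d(x,y)\ge rD)\le g^{1-r+o(1)}$.
\end{theorem}

The encoding object consists of a \emph{core}, which carries the genus, and of subcritical trees attached to it. The trees reach labels about $D$ above and below the median. The difficulty is to prove that the core does not spread the labels any further. We first show that the core has good expansion, so that most of its labels are close to the median. We then cut an edge of the core with an unusual label. This creates two separate branches which both reach that label, and so such an edge is much rarer than a single branch doing the same.

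We close with some comments on related work. Labelled cores were introduced by Chapuy, Marcus and Schaeffer \cite{CMS09}. The description by trees with glued vertices is due to Chapuy \cite{Cha10} and to Chapuy, F\'eray and Fusy \cite{CFF13}. The idea of deducing expansion from ratios of enumeration sequences is taken from \cite{BCL23}. Uniform \emph{unlabelled} one-face maps of growing genus were studied in \cite{Ray15,CKM22}; those results do not apply here, because our maps are biased by their number of labellings. The conjectures of \cite{BCL23} are stated for triangulations, and we do not treat that model.

\textbf{Organisation.} Section \ref{sec:background} collects the encodings and the spinal decomposition. Section \ref{sec:core} describes the geometry of the core. Large labels are studied in Section \ref{sec:labels} and small volumes in Section \ref{sec:volumes}. The results above are deduced in Section \ref{sec:distances}.

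\section{Background on labelled maps and trees}\label{sec:background}

The constants $c,C>0$ may change from line to line, and may depend on $\theta$ and on other fixed parameters. An event holds \textbf{with overwhelming probability} (w.o.p.) if it fails with probability $O(g^{-K})$ for every $K$. We set
\[
M=g/\beta,\qquad H=g^2\beta^{-5}=M^2\beta^{-3},
\]
and note that $\kappa^2\asymp\beta\asymp\lambda\asymp\sqrt{g/n}$, that $\lambda n\asymp M$ and that $n\asymp M/\beta$. Our statements concern every sequence satisfying \eqref{eq:regime}. By extracting subsequences, they therefore hold uniformly when $g$ is replaced by $h\in[g/2,(1+o(1))g]$.

\subsection{The CVS construction in positive genus}

A \textbf{labelling} of a connected graph is an integer function $f$ on its vertices, defined up to an additive constant, which changes by at most $1$ along each edge. Let $U(n,g)$ count rooted labelled one-face maps of genus $g$ with $n$ edges, and let $\un$ be uniform among them.

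The \textbf{successor} of a corner is the next corner in contour order with a smaller label. Draw an arc from each corner to its successor, and from each corner of minimal label to a new vertex $x_*$. By \cite{CMS09}, the arcs form a copy of $\q$ with a uniform distinguished vertex $x_*$, and $(n+2-2g)Q(n,g)=2U(n,g)$. Moreover
\begin{gather}
d(x_*,y)=f(y)-\min f+1,\label{eq:root}\\
|f(c)-f(c')|\le d(c,c')\le f(c)+f(c')-2\min_{[c,c']}f+2,\label{eq:sandwich}
\end{gather}
where $[c,c']$ is a contour interval. The upper bound is obtained by following successors from both corners.

\subsection{Cores, kernels and decorated trees}

The \textbf{core} of $\un$ is what remains after repeatedly deleting leaves. Write $L$ for its number of edges. Its vertices of degree at least $3$ are joined by paths called \textbf{links}, and together these form the \textbf{kernel}. The number $E$ of links lies between $2g$ and $6g-3$. The upper value is attained by trivalent kernels, which have $4g-2$ vertices.

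Given the labelled core, $\un$ is obtained by placing a uniform plane forest in its $2L$ corners, with independent uniform label increments. The number of forests with $k$ trees and $j$ edges is $F(k,j)=\frac{k}{2j+k}\binom{2j+k}{j}$. Following the contour from the root, let $X$ step up when a tree edge is traversed away from the core, and down otherwise. Given the core, $X$ is uniform among the $\binom{2n}{n-L}$ paths with $2n$ steps ending at $-2L$. In particular,
\begin{equation}\label{eq:cores}
U(n,g)=\sum_{\text{rooted labelled cores}}3^{n-L}\binom{2n}{n-L}.
\end{equation}

Let $p_\ell$ be the law of a sum of $\ell$ independent uniform elements of $\{-1,0,1\}$. The law of the uniformly rooted kernel and its link lengths $\ell=(\ell_e)$ is proportional to
\begin{equation}\label{eq:kernel}
\frac LE\binom{2n}{n-L}q(\ell),\qquad q(\ell)=\sum_f\prod_e p_{\ell_e}(\nabla_ef),
\end{equation}
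where $f$ ranges over integer functions on the kernel vertices, up to constants. A first-step decomposition gives, for $b>0$,
\begin{equation}\label{eq:green}
G_b(i):=\sum_{\ell\ge0}e^{-b\ell}p_\ell(i)=\frac{3e^b}{2\sinh k}\,e^{-k|i|},\qquad\text{where } \frac{1+2\cosh k}{3}=e^b .
\end{equation}

We also use a second description. Let $\Omega_g$ be the set of triples $(T,f,\pi)$ such that $T$ is a rooted plane tree with $n$ edges, $f$ is a labelling of $T$, and $\pi$ is a label-preserving permutation of its vertices with $n+1-2g$ cycles, all of odd length. Put $Z_g=|\Omega_g|$. The main theorem of \cite{CFF13} is a bijection between $2^{n+1}$ copies of the rooted one-face maps of genus $g$ and $2^{n+1-2g}$ copies of the pairs $(T,\pi)$. Under it, the graph of the map is the quotient $T/\pi$. Hence $Z_g=4^gU(n,g)$, and for a uniform element of $\Omega_g$ the labelled graph $T/\pi$ has the law of the labelled graph of $\un$.

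Cycles of length at least $3$ are called \textbf{blocks}, and their elements are \textbf{marks}. The \textbf{skeleton} $S$ is the subtree spanned by the marks. Its \textbf{nodes} are the marks and its vertices of degree at least $3$. The core is $S/\pi$, and the links are the paths of $S$ between neighbouring nodes. Given the labelled skeleton and $\pi$, the rest of $T$ is again a uniform labelled forest.

\subsection{Spinal decompositions}

Take a labelled one-face map with $N\ge1$ edges, possibly a tree, and complete it to $n$ edges with a uniform labelled forest. A list of vertices $y_1,y_2,\dots$ of the completed map is reached by growing \textbf{legs}. The $i$th leg is the path to $y_i$ from the union of the initial map and the earlier legs. It starts in a corner of that union and may have length zero.

\begin{lemma}\label{lem:legs}
Prescribe the starting corners and the lengths of the legs, and let $J$ be their total length. The expected number of lists fitting this description is
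\[
R(N,J)=\Big(1+\frac JN\Big)\frac{\binom{2n}{n-N-J}}{\binom{2n}{n-N}}\le\Big(1+\frac JN\Big)\Big(\frac{n-N}{n+N}\Big)^{J}.
\]
The label increments along the legs are independent and uniform. Selecting a corner of the completed map at the tip of a leg multiplies the expectation by at most $4$.
\end{lemma}
\begin{proof}
A completion with such a list is the same as a completion of the enlarged map. The expectation is therefore $F(2N+2J,n-N-J)/F(2N,n-N)$. Selecting a corner splits one tree into two, and $F(k+1,j)\le4F(k,j)$.
\end{proof}

If $N\asymp M$ then $1/N=o(\beta)$, so $R(N,J)\le e^{-c\beta J}$. This bound factorises over the legs. Summing over the length and labels of one leg, started from a given corner with label $i$, produces a factor of at most
\begin{enumerate}[(L1)]
\item $C/\beta$ if there is no constraint;
\item $C\beta^{-1/2}e^{-c\kappa|i-j|}$ if its tip must have label $j$;
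\item $C/\beta$ if a tip with label $j$ has weight $\max(1,e^{(1-\eps)\kappa(j-i)})$, provided that $N\ge(1-\eta)\lambda n$ for a small enough $\eta=\eta(\eps)$.
\end{enumerate}
Here (L2) follows from \eqref{eq:green}. For (L3), convexity gives $(1+2\cosh((1-\eps)\kappa))/3\le e^{(1-\eps)\beta}$, while $R(N,J)\le e^{-(1-\eps/2)\beta J}$. All three bounds tolerate an extra factor $(1+\beta\ell)^C$ for a leg of length $\ell$. When boundedly many legs are grown, each may thus be treated as adding $C/\beta$ corners.

\subsection{Uniform labellings}

The following facts are standard for random Lipschitz functions; compare \cite{BHM00}.

\begin{lemma}\label{lem:lip}
Let $f$ be a uniform labelling of a finite connected graph. Let $y,y'$ be at distance at most $r\ge1$, and set $\Delta=f(y)-f(y')$. Then $\Delta$ is symmetric and log-concave, and $\E e^{s\Delta}\le e^{s^2r/2}$. In particular $\Pb(\Delta=0)\ge c/\sqrt r$. Furthermore, $q(\ell)$ is non-increasing in each $\ell_e$.
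\end{lemma}
\begin{proof}
Normalise $f(y')=0$. The discrete Pr\'ekopa--Leindler inequality of \cite{KL19} states that non-negative functions on $\Z^N$ with $F_1(a)F_2(b)\le F_3(\lfloor\frac{a+b}2\rfloor)F_4(\lceil\frac{a+b}2\rceil)$ satisfy $\sum F_1\sum F_2\le\sum F_3\sum F_4$. Both roundings of the average of two labellings are labellings. Hence $\Pb(\Delta=i-1)\Pb(\Delta=i+1)\le\Pb(\Delta=i)^2$, and the support of $\Delta$ is an interval.

Now reveal $f$ along a shortest path from $y'$ to $y$. Labellings are closed under pointwise minimum and maximum. By Holley's inequality, the conditional mean of $f(y)$ is therefore monotone in the revealed values. It also commutes with the addition of constants. Each martingale increment thus ranges over an interval of length at most $2$, and the Azuma--Hoeffding bound applies.

Finally, $q$ does not depend on $\ell_e$ if $e$ is a bridge. Otherwise it is proportional to $(\nu*p_{\ell_e})(0)$, where $\nu$ is the law of the label difference between the ends of $e$ when this link is deleted. Since $\nu*p_{\ell_e}$ is maximal at $0$, convolving once more with $p_1$ cannot increase its value there.
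\end{proof}

\section{The geometry of the core}\label{sec:core}

\subsection{Lengths}

\begin{lemma}\label{lem:size}
We have $\E L^2\le Cng$. For each $\eps>0$ there is $\eta>0$ such that, w.o.p., $|L-\lambda n|\le\eps\lambda n$ and at most $\eps g$ links are shorter than $\eta/\beta$.
\end{lemma}
\begin{proof}
\textbf{The case $\theta>0$.} Only the concentration of $L$ needs proof. Let $j=\lceil\log^2n\rceil$. By \eqref{eq:BL} and \eqref{eq:cores},
\[
(t_\theta+o(1))^{\pm j}=\frac{U(n\mp j,g)}{U(n,g)}\ge3^{\mp j}\,\E\left[\binom{2n\mp2j}{n\mp j-L}\Big/\binom{2n}{n-L}\right].
\]
We have $\binom{2n-2}{n-1-L}/\binom{2n}{n-L}=\frac{n^2-L^2}{2n(2n-1)}$ and $12t_\theta=1-\lambda^2$. Markov's inequality therefore bounds each tail of $L$ by $e^{-cj}$. As $L\ge2g$, this also confirms that $\lambda>0$.

\textbf{The case $\theta=0$.} Let $\Phi(b)=\sum q(\ell)e^{-bL}$, summed over rooted kernels of genus $g$ and positive lengths. Let $P_b$ be the corresponding probability measure. Keeping only trivalent kernels gives a lower bound for $\Phi(b)$. Every kernel arises from a trivalent one by contracting links, so allowing zero lengths in trivalent kernels gives an upper bound. After summing over lengths, a link has weight $G_b(\nabla_ef)$ in the upper bound, and at least $(1-1/G_b(0))G_b(\nabla_ef)$ in the lower bound.

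Take $b\asymp\beta$, so that $k^2\sim3b\to0$ in \eqref{eq:green}. Comparing a sum with an integral gives
\[
\sum_fe^{-k\sum_e|\nabla_ef|}=e^{O(kg)}k^{-(4g-3)}\int e^{-\sum_e|\nabla_e\phi|}\,d\phi .
\]
The integral is at least $c^g$. In both bounds, a trivalent kernel therefore contributes $e^{o(g)}Ab^{-(5g-3)}$, where $A\ge c^g$ depends only on the kernel and the error is uniform. Consequently, for each fixed $u<1$,
\[
\Phi((1-u)\beta)/\Phi(\beta)=(1-u)^{-5g}e^{o(g)} .
\]
The left side is the mean of $e^{u\beta L}$ under $P_\beta$. Since $\beta\lambda n\sim5g$, Chernoff's bound gives $P_\beta(|L-\lambda n|>\eps\lambda n)\le e^{-cg}$, and $P_\beta(L>u\lambda n)\le e^{-cug}$ for large $u$.

Next consider configurations with at least $\eps g$ short links. Choose these links, in at most $2^{6g}$ ways, and choose a spanning tree of the trivalent kernel. Sum over the increments on its $4g-3$ links, and use $p_\ell\le C(1+\ell)^{-1/2}$ on the other $2g$ links. The weight obtained is at most $C^g\eta^{\eps g/2}\beta^{-(5g-3)}$. For small $\eta$ the $P_\beta$-probability is thus at most $e^{-g}$.

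By \eqref{eq:kernel}, the density of the true law with respect to $P_\beta$ is proportional to $\psi(L)/E$, where $\psi(L)=L\binom{2n}{n-L}e^{\beta L}$. The function $\psi$ is log-concave. At $L=(1+u)\lambda n$, with $|u|\le1/2$, its logarithmic increment is $-2u\lambda+o(\lambda)$. Hence $\psi(L)\ge e^{-o(g)}\max\psi$ whenever $L\sim\lambda n$. It follows that $\Pb\le e^{o(g)}P_\beta$, and all the claims transfer.
\end{proof}

\begin{lemma}\label{lem:links}
\begin{enumerate}[(a)]
\item There is $c_0>0$ such that, w.o.p., any $v\le c_0g$ links have total length at most $C(v\log(g/v)+\log^2g)/\beta$.
\item Given the unlabelled core and a set $I$ of links, the probability that the labels oscillate by at least $y$ on every link of $I$ is at most $\prod_{e\in I}Ce^{-cy^2/\ell_e}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) As long as $L\ge\lambda n/2$, shortening a link by one multiplies the weight \eqref{eq:kernel} by at least $e^{c\beta}$, by Lemma \ref{lem:lip}. Put $u=\lceil1/\beta\rceil$. For integers $k_e\ge0$ with sum $K\le0.4\lambda n/u$, we deduce that, given the kernel,
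\[
\Pb(L\ge0.9\lambda n,\ \ell_e>k_eu\text{ for all }e\in I)\le e^{-cK}.
\]
If $v$ links have total length above $(K+v)u$, then such inequalities hold for some $(k_e)$. There are at most $\binom{6g}{v}\binom{K+v}{v}$ choices of $I$ and $(k_e)$. Taking $K=\lceil Cv\log(g/v)+\log^2g\rceil$ with $C$ large completes the union bound.

(b) By reflection and the Gaussian bounds for $p_\ell$, a walk of length $\ell$ ends at $i$ and oscillates by at least $y$ with probability at most
\[
C\ell^{-1/2}e^{-c(i^2+y^2)/\ell}\,\mathbf 1_{|i|\le\ell}\le Ce^{-cy^2/\ell}p_{K\ell}(i),
\]
where $K$ is a large fixed integer. The probability in question is therefore at most the stated product times $q(\ell')/q(\ell)$, where $\ell'$ is obtained by multiplying the lengths in $I$ by $K$. This ratio is at most $1$.
\end{proof}

\subsection{The cost of a handle}

\begin{lemma}\label{lem:handle}
We have $Z_g\asymp HZ_{g-1}$.
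\end{lemma}
\begin{proof}
\textbf{Lower bound.} The recurrence of Carrell and Chapuy \cite{CC15} reads
\begin{align*}
\frac{n+1}6Q(n,g)={}&\frac{4n-2}3Q(n-1,g)+\frac{(2n-3)(2n-2)(2n-1)}{12}Q(n-2,g-1)\\
&+\frac12\sum_{\substack{k+l=n\\k,l\ge1}}\ \sum_{i+j=g}(2k-1)(2l-1)Q(k-1,i)Q(l-1,j).
\end{align*}
If $\theta>0$, keep only the second term on the right and use \eqref{eq:BL}.

If $\theta=0$, set $r_j=12^jQ(n-j,g)/Q(n,g)$. By \eqref{eq:cores} and Lemma \ref{lem:size}, for $j\le n/2$,
\[
r_j\ge\E\big[(1-4L^2/n^2)_+^j\big]\ge1-Cjg/n .
\]
Let $a_m=(2m+1)Q(m,0)12^{-m}$. Tutte's formula $Q(m,0)=\frac{2\cdot3^m}{(m+1)(m+2)}\binom{2m}m$ gives $\sum_ma_m=4$ and $a_m=O(m^{-3/2})$. Divide the recurrence by $nQ(n,g)$, and keep from the double sum only the terms with a small planar factor:
\[
\frac{n+1}{6n}\ge\frac{4n-2}{36n}r_1+\sum_{m\le n/g}\frac{a_m}{144}\,\frac{2n-2m-3}{n}\,r_{m+2}+cn^2\frac{Q(n-2,g-1)}{Q(n,g)} .
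\]
The first two terms on the right add up to at least $\frac19+\frac1{18}-C\sqrt{g/n}$. The last term is therefore at most $C\sqrt{g/n}$. We conclude because $Q(n-2,g-1)\ge cQ(n,g-1)$ and $H\asymp n^{5/2}g^{-1/2}$.

\textbf{Upper bound.} In an element of $\Omega_g$ choose a mark $u$, in at least $2g$ ways, and remove $u$ and $\pi u$ from their block. The result lies in $\Omega_{g-1}$, and the operation can be undone from the three vertices $\pi^{-1}u,u,\pi u$, which have equal labels. The skeleton loses boundedly many links. By Lemmas \ref{lem:size} and \ref{lem:links}(a), for at least half of $\Omega_g$ it retains $\asymp M$ edges whatever the choice of $u$. Given such a skeleton, (L1) and (L2) bound the expected number of triples with equal labels by $CM^3\beta^{-2}=CgH$. Thus $gZ_g\le CgHZ_{g-1}$.
\end{proof}

\subsection{Expansion}

For a set $A$ of kernel vertices, let $\vol(A)$ be the sum of their degrees in the kernel, and let $\partial A$ be the set of links between $A$ and $A^c$.

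\begin{proposition}\label{prop:expansion}
There exist $\delta,\eps_0>0$ such that the following hold w.o.p. for all $A$.
\begin{enumerate}[(a)]
\item If $\log^2g\le\vol(A)\le\eps_0g$, then $|\partial A|\ge\delta\vol(A)$.
\item If $\vol(A)\ge\eps_0g$ and $\vol(A^c)\ge\eps_0g$, then $|\partial A|\ge g/\log^7g$.
\end{enumerate}
Since the kernel is connected, it follows that
\begin{equation}\label{eq:cheeger}
|\partial A|\ge\min(\vol(A),\vol(A^c))/\log^8g .
\end{equation}
\end{proposition}
\begin{proof}
We work in $\Omega_g$, on the events of Lemmas \ref{lem:size} and \ref{lem:links}(a). A node is said to be in $A$ if its image in $S/\pi$ is.

\textbf{(a) Removing handles.} Take $\delta=1/100$. Suppose that $\vol(A)=v$ is in the given range and that $k=|\partial A|\le\delta v$. Let $A$ contain $m$ marks and $m'$ other nodes. Since $S$ is a tree,
\[
m+3m'\le v\le2(m+m')+k,
\]
so $v\le4m+3k$. If the marks form $b$ blocks, write $m=2a+b$. Then $b\le a$ and $v/15\le a\le v/2$. Turning these marks into fixed points gives an element of $\Omega_{g-a}$, with skeleton $S'$. We bound the number of ways of going back.

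The tree $S$ is obtained from $S'$ by growing $m$ legs, which make up at most $2m$ links. Call a leg exceptional if it starts at a vertex of $S'$ which is not a node in $A$. An exceptional leg contains a link of $\partial A$, so there are at most $k$ of them.

At most $k$ links of $S'$ contain a link of $\partial A$. Once these are deleted, each remaining component has all its nodes in $A$ or none. Let $P$ be the union of the deleted links and of the components in $A$. Given $S'$, there are at most $C^v(g/v)^{\delta v}$ possibilities for $P$. Also, $P$ consists of at most $v/2+k+m$ links of $S$. With $w=v\log(g/v)$, the legs and $P$ thus have total length at most $Cw/\beta$. In particular $|S'|\asymp M$ if $\eps_0$ is small. A non-exceptional leg starts on $P$ or on an earlier leg, so it has at most $Cw/\beta$ possible starting corners. An exceptional leg has at most $Cg/\beta$.

List the marks block by block, following $\pi$. Each configuration has at least $b!$ such lists. There are at most $C^v$ choices for the block sizes and for the set of exceptional legs. Apply (L1) to the first mark of each block and (L2) to the other $2a$ marks. Given $S'$, the expected number of ways of going back is at most
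\[
C^v\Big(\frac gv\Big)^{2\delta v}\sum_{b\le a}\frac1{b!}\Big(\frac w\beta\Big)^{2a+b}\beta^{-b-a}\le C^v\Big(\frac gv\Big)^{2\delta v}\frac{w^{3a}\beta^{-5a}}{a!}.
\]
By Lemma \ref{lem:handle}, $Z_{g-a}/Z_g\le(C\beta^5/g^2)^a$. The probability that such a set exists, for given $v$ and $a$, is therefore at most
\[
C^v(g/v)^{2\delta v}\big((v/g)^2\log^3(g/v)\big)^a .
\]
This is below $e^{-v}$ when $\eps_0$ is small. Summing over $a$ and $v\ge\log^2g$ proves (a).

By (a), every ball of radius $C\log^2g$ in the kernel has volume at least $\eps_0g$. The total volume is at most $12g$, so the kernel has diameter at most $C\log^2g$. The core therefore has diameter at most $C\log^4g/\beta$. We assume this from now on.

\textbf{(b) Adding handles.} Let $\mathcal B$ be the event that the preceding properties hold but (b) fails. On $\mathcal B$, choose an offending set $A$ as a function of the unlabelled pair $(S,\pi)$. Put $k=\lfloor g/\log^7g\rfloor$ and $m=\lfloor g/\log^5g\rfloor$. By Lemma \ref{lem:size}, the links inside $A$ carry at least $cM$ corners, and so do those inside $A^c$.

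Grow $m$ ordered triples of legs from distinct such corners. In each triple, two legs start inside $A$ and one starts inside $A^c$, and all lengths lie between $\lceil1/\beta\rceil$ and $2\lceil1/\beta\rceil$. For each choice, $R(L,J)\ge e^{-Cm}$. We require the three tips of each triple to have the same label. Conditioning a uniform labelling on an equality gives a uniform labelling of a quotient graph, in which distances are no larger. By Lemma \ref{lem:lip}, each of the $2m$ equalities thus has conditional probability at least $c\sqrt\beta/\log^2g$. The expected number of lists obtained is at least
\[
\Pb(\mathcal B)\big(cM^3\beta^{-3}\cdot\beta/\log^4g\big)^m=\Pb(\mathcal B)\big(cgH/\log^4g\big)^m .
\]

Turning the triples into blocks produces an element of $\Omega_{g+m}$. To recover the list, choose the links of $\partial A$ in the new skeleton, and decide which of the resulting components lie on the side of $A$. The new blocks are exactly those meeting both sides. Each element of $\Omega_{g+m}$ is therefore obtained at most $(Cg)^{k+1}3^mm!$ times. Since $Z_{g+m}\le(CH)^mZ_g$,
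\[
\Pb(\mathcal B)\le(Cg)^{k+1}(Cm\log^4g/g)^m\le(Cg)^{k+1}(C/\log g)^m\le e^{-m}.\qedhere
\]
\end{proof}

Let $\m$ be the median label of the corners of the core, taking the midpoint if there is an interval of medians.

\begin{corollary}\label{cor:bulk}
Let $t=t_n$ satisfy $(\log\log g)^2\le t\le(\log g)^{1/3}$. W.o.p., all but $e^{-ct}M$ corners of the core have labels within $Ct^2/\kappa$ of $\m$.
\end{corollary}
\begin{proof}
Call a link bad if its length exceeds $t/\beta$ or its label oscillation exceeds $t/\kappa$. By Lemma \ref{lem:links} and a union bound, w.o.p. there are at most $ge^{-4c_1t}$ bad links, for some $c_1>0$. Put $v_0=ge^{-2c_1t}$ and $v_1=ge^{-c_1t}$.

Let $y_-$ be the least integer with $\vol\{f\le y_-\}\ge v_1$, and $y_+$ the least with $\vol\{f>y_+\}<v_1$. For $y\in[y_-,y_+)$, inequality \eqref{eq:cheeger} shows that at least $v_0$ good links leave $\{f>y\}$. The slab $\{|f-y|\le t/\kappa\}$ therefore has volume at least $v_0$. While its volume is below $\eps_0g$, widening the slab by $t/\kappa$ on each side multiplies the volume by at least $1+\delta/2$. Hence $\{|f-y|\le Ct^2/\kappa\}$ has volume at least $\eps_0g$.

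At most $12/\eps_0$ such slabs can be disjoint, so $y_+-y_-\le Ct^2/\kappa$. At most $3v_1$ links are bad or have an endpoint with label outside $[y_-,y_+]$. Their total length is at most $Ctv_1/\beta$ by Lemma \ref{lem:links}(a).
\end{proof}

\section{Large labels}\label{sec:labels}

\subsection{Upper tail bounds for large labels}

The next proposition is the central estimate of the paper.

\begin{proposition}\label{prop:tail}
Let $y,y'$ be independent uniform vertices of $\un$. For each fixed $r\in(0,4]$,
\[
\Pb(|f(y)-\m|\ge rD)\le g^{-r+o(1)},\qquad \Pb(f(y)-f(y')\ge rD)\le g^{-r+o(1)} .
\]
\end{proposition}
\begin{proof}
\textbf{Outline.} Fix $\eps\in(0,1)$, take $\eta$ as in (L3), and set
\[
s=(1-\eps)\kappa,\qquad\varphi(i)=\min(e^{si},g^4).
\]
Note that $\varphi(i+j)\le\varphi(i)\max(1,e^{sj})$. We work with a uniform element of $\Omega_h$, where $g-\log^5g\le h\le g$, and treat two settings in parallel.
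\begin{enumerate}[(I)]
\item Let $S_+=S$ and $\rho=\m$.
\item Let $o$ be a uniform vertex of $T$, let $S_+$ be $S$ together with the leg to $o$, and let $\rho=f(o)$.
\end{enumerate}
Writing $f(e)$ for the label of the origin of an oriented edge $e$, define
\[
W=\mathbf 1\big\{\big||S_+|-\lambda n\big|\le\eta\lambda n\big\}\sum_{e\text{ oriented edge of }S_+}\varphi(f(e)-\rho),\qquad\Theta_h=\E W\le CMg^4 .
\]
We will show, first in setting (I) and then in setting (II), that uniformly in $h$,
\begin{equation}\label{eq:recursion}
\Theta_h\le Mg^{o(1)}+\tfrac12\max_{1\le a\le\log^2g}\Theta_{h-a}.
\end{equation}
Iterating $\lceil\log^2g\rceil$ times gives $\Theta_g\le Mg^{o(1)}$. Now grow one more leg, to $y$. By (L3), and since $n\asymp M/\beta$, we get $\E\varphi(f(y)-\rho)\le g^{o(1)}$. Replacing uniform vertices of $T$ by uniform vertices of $T/\pi$ only costs a constant factor. The proposition then follows from Markov's inequality and the symmetry $f\mapsto-f$, on letting $\eps\downarrow0$.

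\textbf{Reduction to high edges.} Since $W\le CMg^4$, we may restrict to any event which holds w.o.p. We assume the conclusions of Lemma \ref{lem:size} with tolerance $\eta/2$, of Lemma \ref{lem:links}(a), of Proposition \ref{prop:expansion}, and of Corollary \ref{cor:bulk} for both extreme values of $t$. We also assume that the leg to $o$ has length at most $\log^2g/\beta$.

Let $w=(\log g)^{3/4}/\kappa$, and call $e$ \emph{high} if $f(e)>\m+w$. In setting (I), the edges which are not high contribute at most $CMe^{sw}=Mg^{o(1)}$. In setting (II) they contribute at most $CMe^{sw}\E\varphi(\m-f(o))$. This is again $Mg^{o(1)}$, by the result for setting (I). By (L3), the leg to $o$ contributes at most $CM/(n\beta^2)=o(M)$. It remains to treat high edges of $S$.

Deleting such an edge $e$ splits $T$ into two trees $T_1,T_2$. In each of the two cases below we transform the configuration into one of smaller genus, whose attributes we denote with primes. The vertices, their labels and $o$ are kept, and $S_+$ changes by at most $C\log^4g/\beta$ edges. By Corollary \ref{cor:bulk}, the result has three properties.
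\begin{itemize}
\item The indicator in $W'$ equals $1$.
\item We have $|\m-\m'|\le C(\log\log g)^4/\kappa$. Hence $\varphi(\cdot-\rho)\le\Lambda\varphi(\cdot-\rho')$, where $\Lambda=e^{C(\log\log g)^4}$.
\item All but $\xi M$ corners of $S'_+$ have labels within $w/4$ of $\m'$, where $\xi=e^{-c(\log g)^{1/3}}$.
\end{itemize}

\textbf{Case 1: some block meets both trees.} For a block $B$, let $d_i(B)$ be the number of half-edges of $S$ at vertices of $B\cap T_i$. Put
\[
\sigma=\sum_B\min(d_1(B),d_2(B))\ge1 .
\]
A \emph{move} is performed as follows. Choose a block $B$, and half-edges of $S$ at vertices $u_1\in B\cap T_1$ and $u_2\in B\cap T_2$. Join $u_1$ to $u_2$ by a new edge $e'$, placed just after the chosen half-edges. Delete $e$, passing the root to $e'$ if necessary. Finally remove $u_1$ and $u_2$ from their cycle. The result lies in $\Omega_{h-1}$. Give this move the weight $1/|B|$. Since $|B|\le d_1(B)+d_2(B)$, the moves available for $e$ have total weight at least $\sigma/2$.

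A move can be undone from the following data in the new configuration:
\begin{itemize}
\item the corners $c_1,c_2$ left by the origin and the endpoint of $e$;
\item the edge $e'$, which lies on the path of $T'$ from $c_1$ to $c_2$;
\item the cycle $B'=B\setminus\{u_1,u_2\}$, whose label is $f(e')$;
\item one of the $|B'|(|B'|+1)$ ways to reinsert $u_1,u_2$ into $B'$.
\end{itemize}
After multiplication by the weight $1/(|B'|+2)$, the last two choices together contribute at most the number of vertices $z$ with $f(z)=f(e')$.

We next bound $\sigma$ from below in terms of these data. Suppose that the path from $c_1$ to $c_2$ contains at least $j$ nodes of $S'$ on each side of $e'$, and let $j=j(e')$ be maximal. Every node of $S'$ is a node of $S$, so $T_1$ and $T_2$ each contain at least $j$ nodes of $S$. Let $A$ be the set of vertices of the original kernel with more than half of their half-edges in $T_1$. Exactly $\sigma$ half-edges lie on the side to which their kernel vertex was not assigned. Thus $|\partial A|\le\sigma+1$, while $\vol(A)$ and $\vol(A^c)$ are both at least $j-\sigma$. By \eqref{eq:cheeger},
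\[
\sigma\ge c\,(j(e')+1)/\log^8g .
\]
The tree $(S\setminus e)\cup e'$ contains the path from $c_1$ to $c_2$, and it consists of $S'$ and at most five legs. Only boundedly many nodes of $S$ therefore fail to be nodes of $S'$. Consequently the nodes of $S'$ cut the path into pieces of length at most $C\log^2g/\beta$. For every pair $(c_1,c_2)$ that can occur,
\[
\sum_{e'}\frac{\log^8g}{j(e')+1}\le\frac{C\log^{11}g}{\beta}.
\]

We now condition on the labelled tree $S'_+$, and grow legs to $c_1$, $c_2$ and $z$ in this order.
\begin{itemize}
\item The sum over $c_1$, with weight $\varphi(f(c_1)-\rho')$, gives at most $CW'/\beta$ by (L3).
\item We have $|f(c_2)-f(c_1)|\le1$, and both labels exceed $\m'+w/2$. By (L2), the sum over $c_2$ gives at most
\[
C\beta^{-1/2}\big(\xi M+\beta^{-1}+Me^{-c\kappa w}\big)\le C\xi M\beta^{-1/2}.
\]
\item The path is now determined. For each $e'$ on it, the sum over $z$ gives at most $CM\beta^{-1/2}$ by (L2).
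\end{itemize}
By Lemma \ref{lem:handle}, the contribution of Case 1 to $\Theta_h$ is at most
\[
C\Lambda\,\frac{Z_{h-1}}{Z_h}\cdot\frac{\log^{11}g}{\beta}\cdot\frac{\Theta_{h-1}}{\beta}\cdot\frac{\xi M^2}{\beta}\le C\Lambda\xi\log^{11}g\cdot\Theta_{h-1}=o(1)\,\Theta_{h-1}.
\]

\textbf{Case 2: no block meets both trees.} The link containing $e$ is then a bridge of the kernel. By Proposition \ref{prop:expansion}, one of its sides has volume less than $\log^2g$. Turn all marks on that side into fixed points. This lowers the genus by some $a\in[1,\log^2g]$.

To go back, first grow a leg from $S'_+$ which ends with $e$; no leg is needed if $e$ already belongs to $S'_+$. With weight $\varphi(f(e)-\rho')$, this gives at most $CW'/\beta$ if $e\notin S'_+$, and at most $W'$ otherwise. Then grow legs to the $2a+b$ removed marks, which form $b\le a$ blocks. Each of these legs starts beyond $e$, so it has at most $\log^5g/\beta$ possible starting corners. If $e\notin S'_+$, the first of them has only one. By (L1), (L2) and Lemma \ref{lem:handle}, the contribution for a given $a$ is at most
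\[
C^a\Lambda\frac{Z_{h-a}}{Z_h}\,\Theta_{h-a}\sum_{b\le a}\Big(\frac{\log^5g}{\beta}\Big)^{2a+b}\beta^{-a-b}\le\Lambda\Big(\frac{C\log^{15}g}{g^2}\Big)^a\Theta_{h-a}.
\]
Summing over $a$ and adding Case 1 proves \eqref{eq:recursion}.
\end{proof}

\subsection{Lower tail bounds for large labels}

Fix $\eps\in(0,1/10)$. In this subsection, labels in a tree of the forest are measured from the label of its root. A tree is \textbf{tall} if its maximal label is at least $(1-\eps)D$ and its minimal label exceeds $-\eps D$. It is \textbf{deep} if it becomes tall when its labels are negated.

\begin{proposition}\label{prop:tall}
With probability tending to one:
\begin{enumerate}[(a)]
\item the forest contains at least two tall trees and at least one deep tree;
\item the tree containing a uniform vertex outside the core has all its labels in $[-\eps D,\eps D]$.
\end{enumerate}
\end{proposition}
\begin{proof}
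Condition on the core. We may assume that $L\sim\lambda n$. By the local limit theorem for binomial laws, the first $n$ steps of $X$ have bounded density with respect to a walk with independent steps, each going up with probability $(n-L)/2n$. The excursions of this walk above its running minimum code independent geometric Bienaym\'e--Galton--Watson trees with mean $\mu=(n-L)/(n+L)$.

Define $k$ by $(1+2\cosh k)/3=1/\mu$, so that $k\sim\kappa$, and put $\omega=e^{-k}$. By the formula of Bouttier, Di Francesco and Guitter \cite{BDG03}, such a tree reaches the label $i\ge0$ with probability
\[
u(i)=\frac{\omega^i(1-\omega)(1-\omega^2)}{(1-\omega^{i+1})(1-\omega^{i+2})}.
\]
In particular $u(i)\asymp k^2e^{-ki}$ when $ki\ge1$.

(a) Let $r=\lceil(1-\eps)D\rceil$, $r'=\lceil\eps D\rceil$ and $j=\lfloor r'/2\rfloor$. Suppose that a tree has a vertex with label $r$ and another with label $-r'$, and consider their last common ancestor. Either its ancestral line hits $-j$, or it hits $r-j$, or the ancestor has a label in $(-j,r-j)$. The expected number of vertices which are the first on their line to have label $i$ is $e^{-k|i|}$. The expected total number of vertices is $O(k^{-2})$. By the branching property, the three cases together have probability at most
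\[
e^{-kj}u(r+j)+e^{-k(r-j)}u(r-j+r')+Ck^{-2}\cdot k^4e^{-k(r+r')}=o(u(r)).
\]
A tree is therefore tall with probability at least $\kappa^2g^{-1+\eps/2}$, and deep with the same probability. Since $L\kappa^2\asymp g$, the excursions numbered from $L/4$ to $L/2$ include two tall trees and a deep one with probability tending to one. They are completed within $n$ steps, because $L\gg\sqrt n$. By Lemma \ref{lem:legs}, the distance from the root corner to the core is $O(1/\beta)=o(L)$ in probability. These excursions thus code entire trees of the forest.

(b) A uniform vertex outside the core has bounded density with respect to the vertex of the root corner, so we consider the latter. With probability tending to one, its leg has length at most $\sqrt{\log g}/\beta$ and labels $o(D)$. The subtrees on the forward side of the leg are then among the first $1+\sqrt{\log g}/\beta$ excursions. For the independent walk, each excursion has a label beyond $\pm\eps D/2$ with probability at most $C\kappa^2g^{-\eps/3}$. A union bound handles the forward side, and reflection handles the other.
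\end{proof}

\section{Small volumes}\label{sec:volumes}

To pass from uniform vertices to extremal ones, we need a lower bound on the volume of every ball. As in \cite{ACM24}, we obtain it from \eqref{eq:sandwich} by cutting the contour into short intervals.

\begin{lemma}\label{lem:volume}
Fix $\eps>0$. W.o.p., every vertex of $\un$ is within $d$-distance $C/\kappa$ of at least $ng^{-1-2\eps}$ vertices of $\un$.
\end{lemma}
\begin{proof}
We may assume that $n>g^{1+2\eps}$, since otherwise the vertex itself suffices. Then $\theta=0$. Condition on a core with $L\le2\lambda n$, and cover the contour by $O(g^{1+\eps})$ intervals of $b=\lfloor ng^{-1-\eps}\rfloor$ steps. Note that $b\ge g^\eps-1$. By Hoeffding's inequality, w.o.p. each interval contains at least $b/4$ up-steps of $X$, and hence at least $b/4$ distinct vertices.

The distance in $\un$ between corners $i<j$ is at most $X_i+X_j-2\min_{[i,j]}X$. When $j-i\le b$, the drift satisfies $(j-i)L/n\le C\sqrt{j-i}$. The maximal inequality for sampling without replacement then bounds the $p$th moment of this distance by $C_p(j-i)^{p/2}$. By Lemma \ref{lem:lip},
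\[
\E|f(j)-f(i)|^{2p}\le C_p(j-i)^{p/2}.
\]
For $p>2$, Kolmogorov's chaining argument shows that the labels oscillate by more than $1/\kappa$ on a given interval with probability at most $C_p(b\kappa^4)^{p/2}\le C_pg^{-\eps p/2}$. Since $p$ is arbitrary, w.o.p. this happens on no interval. By \eqref{eq:sandwich}, each interval then has $d$-diameter at most $C/\kappa$.
\end{proof}

\section{Distances and diameter}\label{sec:distances}

\subsection{Upper bounds}

\begin{proof}[Proof of Theorem \ref{thm:tail} and of the upper bounds in Theorem \ref{thm:main}]
We may take $x=x_*$. By Lemma \ref{lem:volume}, w.o.p. a proportion at least $g^{-1-2\eps}$ of the vertices of $\un$ have labels at most $\min f+C/\kappa$. Hence, by \eqref{eq:root},
\[
\Pb(d(x,y)\ge rD)\le Cg^{1+2\eps}\,\Pb\big(f(y)-f(y')\ge rD-C/\kappa\big)+O(g^{-10}).
\]
As $\eps$ is arbitrary, Proposition \ref{prop:tail} yields Theorem \ref{thm:tail}.

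On the event of Lemma \ref{lem:volume}, if some vertex is at distance $rD$ or more from $x$, then a proportion at least $cg^{-1-2\eps}$ of all vertices are at distance $(r-o(1))D$ or more from $x$. For the diameter, the same remark applies at both ends. Therefore, for $r\in(1,4]$,
\[
\Pb\big(\max_zd(x,z)\ge rD\big)\le g^{2-r+o(1)},\qquad\Pb(\diam(\q)\ge rD)\le g^{3-r+o(1)}.\qedhere
\]
\end{proof}

\subsection{Lower bounds}

We need one deterministic fact. Its first part plays the role of the cactus bound in \cite{ACM24}.

\begin{lemma}\label{lem:exit}
Let $\tau$ be the tree attached at a corner $c$ of the core, and let $\tau^\circ$ be its set of non-root vertices. Suppose that all labels in $\tau$ are at least $f(c)-j$, and that a label smaller than $f(c)-j-1$ occurs elsewhere.
\begin{enumerate}[(a)]
\item If $u\in\tau^\circ$ and $v\notin\tau^\circ$, then $d(u,v)\ge f(u)-f(c)+d(c,v)-j-1$.
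\item Deleting $\tau^\circ$ from $\un$ changes the distance between any two remaining vertices of the associated quadrangulation by at most $2j+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c^-$ and $c^+$ be the first and last corners of $\tau$. An arc entering $\tau^\circ$ starts either at the root of $\tau$, or at an earlier corner $c'$ whose label lies in $[f(c)-j+1,f(c)]$ and is minimal on $[c',c^-]$. An arc leaving $\tau^\circ$ ends at the root or at one of the first $j+1$ iterated successors of $c^+$. After the deletion, the arcs from the corners $c'$ also end at such successors. No other adjacency changes.

All these endpoints outside $\tau^\circ$ have label at most $f(c)$. By \eqref{eq:sandwich}, they are within distance $j+1$ of $c$ in both quadrangulations. For (a), stop a geodesic from $u$ to $v$ when it first leaves $\tau^\circ$. For (b), take a geodesic in either quadrangulation, and reroute it through $c$ between its first and last altered arcs.
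\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm:main}]
Fix a small $\eps>0$. Each assertion below holds with probability tending to one, and $C$ does not depend on $\eps$.

Given the labelled core, the trees of the forest are exchangeable. By Corollary \ref{cor:bulk}, a uniformly chosen tall or deep tree is therefore attached at a corner with label $\m+o(D)$. Proposition \ref{prop:tall}(a) gives
\[
\min f\le\m-(1-2\eps)D,\qquad\max f\ge\m+(1-2\eps)D .
\]
Also $f(y)=\m+o(D)$ by Proposition \ref{prop:tail}. In view of \eqref{eq:root}, this proves the first two limits.

For the diameter, choose uniformly two tall trees $\tau_1,\tau_2$, attached at corners $c_1,c_2$. We claim that
\begin{equation}\label{eq:feet}
d(c_1,c_2)\ge(1-C\eps)D .
\end{equation}
Sample independent uniform vertices $y_1,y_2$ outside the core, and let $\tau_1',\tau_2'$ be their trees. The pair $(y_1,y_2)$ has bounded density with respect to a uniform pair of vertices of $\q$. Hence $d(y_1,y_2)\ge(1-\eps)D$ by the first limit. By Proposition \ref{prop:tall}(b), the labels of $\tau_i'$ stay within $\eps D$ of its root label. These two trees are thus not tall, and they are distinct by \eqref{eq:sandwich}.

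Exchange the positions of $\tau_i$ and $\tau_i'$ for $i=1,2$, with $y_i$ following its tree. Let $d^*$ be the resulting metric. The exchange preserves the law, so $d^*(y_1,y_2)\ge(1-\eps)D$. Since $\tau_i'$ is now attached at $c_i$, inequality \eqref{eq:sandwich} gives $d^*(c_1,c_2)\ge(1-C\eps)D$.

The two configurations agree once the four trees are deleted. These trees descend by at most $\eps D$, their corners have labels $\m+o(D)$, and a deep tree is present elsewhere. Applying Lemma \ref{lem:exit}(b) four times in each configuration proves \eqref{eq:feet}.

Finally, let $u_i$ be a vertex of maximal label in $\tau_i$. Two applications of Lemma \ref{lem:exit}(a) give
\[
d(u_1,u_2)\ge2(1-\eps)D+d(c_1,c_2)-C\eps D\ge(3-C\eps)D .
\]
Letting $\eps\downarrow0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surfaces}]
Multiply distances in $\q$ by $(90g/n)^{1/4}/\log g$, and distances in $\mathbf S_g$ by $(80g)^{1/4}/\log g$. For fixed $g$, the first space converges in law to the second by \cite{BM22}, since $90=80\cdot\frac98$. Choose an increasing sequence $n_g\ge g^2$ along which the laws of the two diameters, and those of the two typical distances, are within $1/g$ in the Prokhorov metric. Theorem \ref{thm:main} applies along this sequence with $\theta=0$.
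\end{proof}

\section*{Table of notation}

\begin{tabular}{p{3cm}p{12cm}}
$\q$, $d$, $x_*$ & the quadrangulation, its graph distance and its distinguished vertex\\
$\un$, $f$, $X$ & the one-face map, its labelling and its contour path\\
$L$, $E$, $\m$ & size of the core, number of links and median label of the core\\
$(T,f,\pi)$, $S$ & a decorated tree and its skeleton\\
$\Omega_g$, $Z_g$ & the set of decorated trees of genus $g$ and its cardinality\\
$\lambda$, $\beta$, $\kappa$, $D$ & the parameters in \eqref{eq:kappa}\\
$M$, $H$ & the orders of $L$ and of $Z_g/Z_{g-1}$
\end{tabular}

\end{document}
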